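\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}

\title{Shortest even directed cycles via box cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic, strongly polynomial algorithm that finds a minimum-weight even cycle in a digraph with nonnegative arc weights. The same algorithm finds a minimum-cost circulation under a congruency constraint of fixed modulus and, for fixed $k$, a lightest family of $k$ disjoint directed cycles.

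\medskip
\noindent\textbf{AI Statement.} This note and its proofs were produced by Claude, an AI model. They have not been refereed.
\end{abstract}

\section{Introduction}

In the \emph{shortest even cycle problem}, we are given a digraph with nonnegative arc weights, and we look for a cycle of minimum weight among those with an even number of arcs. All cycles in this note are directed and simple.

A shortest odd cycle is easy to find, because every odd closed walk contains an odd cycle. Even closed walks have no such property, and merely deciding whether an even cycle exists is equivalent to P\'olya's permanent problem~\cite{VY}. The decision problem was solved by Robertson, Seymour and Thomas~\cite{RST} and by McCuaig~\cite{McC}, through a structure theorem that gives no control over the length of the cycle.

The first polynomial algorithm for a shortest even cycle is due to Bj\"orklund, Husfeldt and Kaski~\cite{BHK}, and their approach was recently refined by Chen et al.~\cite{CCLMW}. These algorithms are randomized. They also record lengths as exponents of a polynomial, so they can only handle small integer weights. To our knowledge, no deterministic polynomial algorithm was known even for unit weights, and no polynomial algorithm of any kind was known for general weights. We settle both questions.

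\begin{theorem}\label{thm:even}
The shortest even cycle problem can be solved in deterministic strongly polynomial time.
\end{theorem}

We prove a more general statement. A \emph{packing} is the arc set of a possibly empty family of vertex-disjoint cycles. If arcs have labels in an abelian group, the label of an arc set is the sum of the labels of its arcs.

\begin{theorem}\label{thm:main}
Fix a finite abelian group $\Gamma$. Given a digraph with nonnegative arc weights and arc labels in $\Gamma$, and given $g\in\Gamma$ and $b\in\bZ_2$, one can find in deterministic strongly polynomial time a lightest packing that has label $g$ and whose number of cycles is $b$ modulo $2$, or report that there is none.
\end{theorem}

To deduce Theorem~\ref{thm:even}, give every arc the label $1\in\bZ_2$ and try both pairs with $g\ne b$. Every such packing contains an even cycle, and every even cycle is such a packing. Section~\ref{sec:more} gives two further applications. The exponents are very large, and we make no attempt to optimize them.

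Our starting point is the algorithm of Lochet, Ramanujan and Saurabh~\cite{LRS} for directed disjoint shortest paths. They use distances as coordinates. A distance can increase only slowly along a path, so by averaging some threshold is crossed by few solution arcs, and one can run a dynamic program over the resulting boxes. A shortest even cycle need not consist of shortest paths, so we use distances in residual digraphs of small flows instead. Section~\ref{sec:boxes} shows that these give good boxes unless the optimum has a cheap, highly connected system of shortcuts, which we call a hub. Section~\ref{sec:hubs} shows that hubs do not exist.

That section borrows several ideas. Its core is an irrelevant-arc statement in the spirit of Robertson and Seymour~\cite{RS}, applied to a haven in the sense of Johnson et al.~\cite{JRST}. The algebraic treatment of the sign of a permutation goes back to Valiant's computation of the permanent modulo $4$~\cite{Val} and to~\cite{BHK}. The matrices we construct are linear multicast codes, as in Koetter and M\'edard~\cite{KM}. We do not use the structure theorem of~\cite{RST,McC}.

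\section{Residual distances and box cuts}\label{sec:boxes}

Fix an instance of Theorem~\ref{thm:main}, with digraph $D$, weights $w$ and labels $\gamma$. A \emph{solution} is a packing with the prescribed label and parity. Constants hidden in $\cO(\cdot)$ depend only on $\Gamma$.

Subdivide every arc, and then split every original vertex into an in-copy and an out-copy joined by an arc. The added arcs get weight and label zero. The resulting digraph, still called $D$, has no loops, parallel arcs or opposite arcs, and \emph{every vertex has in-degree one or out-degree one}. Let $n$ be its number of vertices. Next, add $\varepsilon 2^i$ to the weight of the $i$-th arc, for a sufficiently small $\varepsilon>0$. Now all weights are positive, and distinct arc sets have distinct weights. The algorithm only adds, subtracts and compares weights, so it can treat $\varepsilon$ symbolically. Let $\kappa=2|\Gamma|$.

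\begin{observation}\label{obs:basic}
\emph{(a)} An arc set is a packing if and only if every vertex has equal in-degree and out-degree in it.
\emph{(b)} Reversing the arcs of a packing does not change the number of arcs entering or leaving any vertex set.
\emph{(c)} Every solution contains a solution with at most $\kappa$ cycles.
\end{observation}

\begin{proof}
Part (a) follows from the degree condition. Part (b) holds because a packing enters and leaves a set equally often. For (c), give each cycle the value $(\text{its label},1)\in\Gamma\times\bZ_2$. By comparing partial sums, any $\kappa$ cycles include a nonempty subfamily of total value zero, and we can remove it.
\end{proof}

Assume that a solution exists, and let $L$ be the unique lightest one. It has at most $\kappa$ cycles. Deleting one arc from each of them leaves paths that we call \emph{lanes}. An \emph{interval} is a subpath of a lane, possibly a single vertex. Partitions into intervals are partitions of vertex sets. Note that an interval of weight $x$ can be partitioned into at most $x/y+1$ intervals of weight at most $y$.

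\begin{definition}
An \emph{$(m,M)$-hub} consists of $m$ disjoint intervals of one lane, called \emph{blocks}, and a subgraph $H$ of $D$ such that every block has weight at least $M\cdot w(H)$, and $H$ contains $m$ arc-disjoint paths from each block to each other block.
\end{definition}

\begin{lemma}\label{lem:nohub}
There are integers $m\ge2$ and $M\ge1$, depending only on $\Gamma$, such that there is no $(m,M)$-hub.
\end{lemma}

We prove Lemma~\ref{lem:nohub} in Section~\ref{sec:hubs}. With these values of $m$ and $M$, set
\[
c=20m^3,\qquad C=3\kappa c+2,\qquad \Lambda=9MC^2 .
\]

A \emph{small flow} is a union $F$ of fewer than $C$ arc-disjoint paths that is lightest among all arc sets with the same excess (in-degree minus out-degree) at every vertex. It is determined by the ends of its paths. Hence there are $n^{\cO(1)}$ small flows, and they can be listed using shortest augmenting paths. The \emph{residual digraph} $D_F$ is obtained from $D$ by reversing the arcs of $F$ and negating their weights. It has no negative cycle.

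\begin{definition}
Let $F,F'$ be small flows and let $a,a'$ be vertices. Let $d(v)$ be the distance from $a$ to $v$ in $D_F$, and let $d'(v)$ be the distance from $v$ to $a'$ in $D_{F'}$; both may be infinite. For $\theta\in\mathbb{R}$, the set $\{v: d(v)\le\theta \text{ and } d'(v)\le\theta\}$ is a \emph{box}. An arc $uv$ of $D$ \emph{climbs} $\theta$ if $d(u)\le\theta<d(v)$, and it \emph{descends} $\theta$ if $d'(v)\le\theta<d'(u)$.
\end{definition}

There are $n^{\cO(1)}$ boxes, and they can be listed in polynomial time.

\begin{observation}\label{obs:step}
Every $\theta$ is climbed by fewer than $C$ arcs of $F$. The values climbed by an arc $e\notin F$ form a set of measure at most $w(e)$. The same holds for descending, with $F'$ in place of $F$.
\end{observation}

\begin{proof}
If $uv\notin F$, then $d(v)\le d(u)+w(uv)$. If $uv\in F$, then $d(u)\le d(v)-w(uv)$, so $d$ is nondecreasing along each path of $F$. The case of $d'$ is symmetric.
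\end{proof}

We now describe the intervals that can be enclosed in a box. Let $\sigma>0$. A set $Q\subseteq V(L)$ is \emph{$\sigma$-spread} if every interval containing two of its vertices has weight more than $\Lambda\sigma$. For an interval $I$, let $\phi(I,Q)$ be the minimum total weight of $|Q|$ arc-disjoint paths that start in $I$, one ending at each vertex of $Q$. Trivial paths are allowed, and $\phi(I,Q)=\infty$ if there are no such paths. Define $\phi'(I,Q)$ in the same way for paths from $Q$ to $I$.

The interval $I$ is \emph{$\sigma$-rich} if some $\sigma$-spread set $Q$ of size $C$ satisfies $\phi(I,Q)\le 4C\sigma$ and $\phi'(I,Q)\le4C\sigma$. It is \emph{$\sigma$-good} if $w(I)\le\sigma$ and it is not $\sigma$-rich. We write $\sigma'=\sigma/(4C)$. Our goal is Lemma~\ref{lem:cut}, which encloses a $\sigma$-good interval in a box that meets $L$ in a bounded number of $\sigma'$-good intervals and single vertices.

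\begin{lemma}\label{lem:enclose}
Let $I$ be a $\sigma$-good interval from $a$ to $a'$. There are small flows $F,F'$ and a set $U\subseteq V(L)$ such that $d,d'\le\sigma$ on $I$, $\max(d,d')>4\sigma$ on $V(L)\setminus U$, and $U$ can be partitioned into fewer than $C$ intervals of weight at most $2\Lambda\sigma$.
\end{lemma}

\begin{proof}
Let $Q$ be a largest $\sigma$-spread set of size at most $C$ such that $\phi(I,Q)$ and $\phi'(I,Q)$ are at most $4\sigma|Q|$. Since $I$ is not $\sigma$-rich, $|Q|<C$. Let $F$ and $F'$ attain $\phi(I,Q)$ and $\phi'(I,Q)$. These are small flows. They contain no arc of $I$, as otherwise one of their paths could be shortened. Hence $d,d'\le w(I)\le\sigma$ on $I$.

Let $U$ be the set of vertices within distance $\Lambda\sigma$ of $Q$ along a lane, in either direction. It has the required partition. If $q\in V(L)\setminus U$, then $Q\cup\{q\}$ is $\sigma$-spread. By the choice of $Q$, adding $q$ increases $\phi$ or $\phi'$ by more than $4\sigma$. Augmenting $F$ along a shortest $a$--$q$ path of $D_F$ shows that $\phi$ increases by at most $d(q)$. Similarly, $\phi'$ increases by at most $d'(q)$.
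\end{proof}

\begin{lemma}\label{lem:fewrich}
In the setting of Lemma~\ref{lem:enclose}, let $J$ be an interval with $w(J)\le\sigma'$ on which $d,d'\le2\sigma$. Then $J$ contains only $\cO(1)$ pairwise disjoint $\sigma'$-rich intervals.
\end{lemma}

\begin{proof}
Let $J_1,\dots,J_N$ be disjoint $\sigma'$-rich intervals in $J$. We construct a hub if $N$ is large. Each $J_i$ comes with a $\sigma'$-spread set $Q_i$ of size $C$, with arc-disjoint \emph{outward paths} from $J_i$ to the vertices of $Q_i$, and with arc-disjoint \emph{return paths} from these vertices to $J_i$. Each of the two families has total weight at most $4C\sigma'=\sigma$.

Partition $U$ into $\cO(1)$ intervals of weight at most $\sigma'$, called \emph{cells}, and choose $\eta\in[2\sigma,4\sigma]$ uniformly at random. We give some of the vertices $q\in Q_i$ a \emph{tag}, of one of three kinds.
\begin{enumerate}
\item If $q\in U$, its tag is its cell.
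\item If $q\notin U$ and $d(q)>4\sigma$, some arc of its outward path climbs $\eta$. If such an arc belongs to $F$, we take one as the tag.
\item Otherwise $d'(q)>4\sigma$, so some arc of its return path descends $\eta$. If such an arc belongs to $F'$, we take one as the tag.
\end{enumerate}
By Observation~\ref{obs:step}, the expected number of untagged vertices of $Q_i$ is at most $(\sigma+\sigma)/(2\sigma)=1$. So we can fix $\eta$ such that at least half of the sets $Q_i$ have at most two untagged vertices. Each of these sets has $c$ vertices on a common lane with tags of a common kind. These $c$ tags are distinct, because $Q_i$ is $\sigma'$-spread and its paths in each direction are arc-disjoint.

There are $\cO(1)$ possible tags. Thus, if $N$ exceeds some constant, $c+1$ of the sets yield the same lane, the same kind and the same $c$ tags. Rename the corresponding intervals $J_0,\dots,J_c$, in their order along $J$. Identify the tags with $[c]$, and let $q_{i,h}$ be the chosen vertex of $Q_i$ with tag $h$. Let $H$ be the union of $J$ and of the outward and return paths of these vertices. Then
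\[
w(H)\le\sigma'+2(c+1)\sigma\le 9C^2\sigma'=\Lambda\sigma'/M .
\]

Choose $i,j,h,h'\in[c]$ independently and uniformly. Consider the walk in $H$ that follows the return path of $q_{i-1,h}$, then $J$, and then the outward path of $q_{i,h'}$. For tags of the second kind, we modify it by switching at the arc $h'$ to the outward path of $q_{j-1,h'}$. For tags of the third kind, we modify it by reaching the arc $h$ along the return path of $q_{j,h}$. A fixed arc lies on each of the at most three outward or return paths involved with probability at most $1/c$. It lies on the part of $J$ that we use with probability at most $2/c$. Hence it lies on the walk with probability at most $5/c$.

An \emph{atom} is a cell if the tags are of the first kind, and a single vertex otherwise. In all three cases, the atoms containing the two ends of the walk are independent and have the same distribution $\mu$, and each atom has mass at most $1/c$. Scanning the lane, we find $m$ disjoint intervals that split no atom and have mass between $1/(2m)$ and $1/(2m)+1/c\le1/m$. We take them as blocks. A block has mass more than $1/c$, so it contains two vertices of some $Q_i$, and its weight exceeds $\Lambda\sigma'\ge M\cdot w(H)$.

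Finally, condition on the walk going from one given block to another. Each arc is then used with probability at most $20m^2/c=1/m$. So at least $m$ arcs are needed to meet all such walks, and Menger's theorem gives $m$ arc-disjoint paths. This is an $(m,M)$-hub, contradicting Lemma~\ref{lem:nohub}.
\end{proof}

The next proof is the averaging argument of~\cite{LRS}, applied to $d$ and $d'$.

\begin{lemma}\label{lem:cut}
There is a constant $p=\cO(1)$ with the following property. For every $\sigma$-good interval $I$, there are a box $X$ and a partition of $X\cap V(L)$ into at most $p$ intervals, each $\sigma'$-good or a single vertex, such that $V(I)$ is a union of parts.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:enclose}, choose $\theta\in[\sigma,2\sigma]$ uniformly at random, and let $X$ be the corresponding box. Then $V(I)\subseteq X\cap V(L)\subseteq U$.

Let $S$ be one of the intervals partitioning $U$. By Observation~\ref{obs:step}, the expected number of arcs of $S$ that climb $\theta$ is at most $2\Lambda+C$. Along $S$, the function $d$ passes above $\theta$ and returns below it alternately. So the truth value of $d\le\theta$ changes at most $2(2\Lambda+C)+1$ times in expectation, and the same holds for $d'$. Therefore, for some $\theta$, the set $X\cap V(L)$ can be partitioned into $\cO(1)$ intervals of weight at most $2\Lambda\sigma$. Refine this into a partition into $\cO(1)$ intervals of weight at most $\sigma'$, such that $V(I)$ is a union of parts.

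From each part, repeatedly remove a shortest $\sigma'$-rich initial interval, as long as there is one. By Lemma~\ref{lem:fewrich}, this stops after $\cO(1)$ steps, and what remains is empty or $\sigma'$-good. Each removed interval is a single vertex, or a $\sigma'$-good interval followed by a single vertex.
\end{proof}

\section{Excluding hubs}\label{sec:hubs}

In this section we prove Lemma~\ref{lem:nohub}. Let $G$ be a subgraph of $D$ containing a solution $L'$. An arc is \emph{essential} in $G$ if it belongs to every solution contained in $G$. We first show that essential arcs cannot cut a cycle into many highly connected parts. Weights play no role until the last step.

\paragraph{A vanishing criterion.}
Let $R$ be obtained from $G$ by reversing the arcs of $L'$ and negating their labels. By Observation~\ref{obs:basic}, every vertex of $R$ has in-degree or out-degree at most one, and $S\mapsto L'\triangle S$ is a bijection from the packings of $R$ to those of $G$. Call $S$ \emph{neutral} if $L'\triangle S$ is a solution. Let $\bF$ be the algebraic closure of $\bF_2$. With one variable for each arc of $R$, define
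\[
P(x)=\sum_{S\text{ neutral}}\ \prod_{e\in S}x_e\ \in\bF[x].
\]
The constant term of $P$ is $1$, and the variables of essential arcs do not occur in $P$.

Write $\Gamma=\Gamma_2\times\Gamma_o$, where $|\Gamma_2|$ is a power of two and $|\Gamma_o|$ is odd. A \emph{character} is one of the $|\Gamma_o|$ homomorphisms $\chi:\Gamma\to\bF^*$; they are all trivial on $\Gamma_2$. Let $A_\chi(x)$ be the matrix indexed by $V(R)$ with ones on the diagonal, with entry $\chi(\gamma(uv))x_{uv}$ in position $(v,u)$ for every arc $uv$ of $R$, and with zeros elsewhere. Let $\Delta=|\Gamma|+1$.

\begin{lemma}\label{lem:vanish}
Give the variables values in a field containing $\bF$. If $\dim\ker A_\chi(x)>\Delta$ for every character $\chi$, then $P(x)=0$.
\end{lemma}

\begin{proof}
Let $z$ be the incidence vector of a packing $S$ of $R$. Then $S$ is neutral if and only if $\gamma(S)=0$ and the number of cycles of $L'\triangle S$ is $b$ modulo $2$.

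Consider a cyclic factor $\bZ_q$ of $\Gamma_2$. Let $y$ be the corresponding coordinate of $\gamma(S)$, written as a linear form in $z$ with nonnegative integer coefficients. By Lucas' theorem, $\binom{y+q-1}{q-1}$ is odd if and only if $q$ divides $y$. This polynomial in $z$ takes integer values on $0/1$ vectors, so its multilinear form has integer coefficients. It has degree at most $q-1$.

The packing $L'\triangle S$ defines a permutation $\pi$ of $V(G)$, which maps the tail of each of its arcs to the head and fixes the other vertices. The indicator of $\pi(u)=v$ is an affine function of $z$. Modulo $2$, the number of cycles of the packing equals its number of arcs plus the number of inversions of $\pi$. So this parity is a polynomial of degree at most two in $z$.

Multiplying these conditions gives a multilinear polynomial $f$ over $\bF_2$, of degree at most $\Delta$, such that $f(z)\sum_\chi\chi(\gamma(S))$ is the indicator of neutrality. Hence $P$ is a linear combination of the sums
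\[
\sum_{S\supseteq T}\ \prod_{e\in S}\chi(\gamma(e))x_e ,
\]
where $T$ is a set of at most $\Delta$ arcs and $S$ ranges over packings. Such a sum is empty if two arcs of $T$ share a head or a tail. Otherwise, as the characteristic is two, it is a multiple of the minor of $A_\chi(x)$ obtained by deleting the $|T|$ rows and $|T|$ columns of the arcs of $T$. This minor is zero when $\dim\ker A_\chi(x)>\Delta$.
\end{proof}

\paragraph{Essential arcs.}
Set $r=(\Delta+1)|\Gamma_o|$, $u=6r^2+3$ and $m_0=7r^2u$.

\begin{lemma}\label{lem:essential}
No cycle of $L'$ has $m_0$ essential arcs whose deletion leaves $m_0$ paths such that $G$ contains $m_0$ arc-disjoint paths from each of them to each other one.
\end{lemma}

\begin{proof}
Suppose otherwise. In $R$, the reversed cycle reads $Z_1,e_1,Z_2,e_2,\dots,Z_{m_0},e_{m_0}$, where the $e_k$ are the essential arcs and the $Z_k$ are paths, called \emph{segments}. Indices are taken modulo $m_0$. By Observation~\ref{obs:basic}(b) and Menger's theorem, $R$ contains $m_0$ arc-disjoint paths from each segment to each other segment. After subdividing the arcs $e_k$, we may assume that the head $s_k$ of $e_k$ has in-degree one.

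\smallskip
\emph{Step 1: receivers.} A \emph{feeding system} for a final subpath $B$ of $Z_k$ is a family of $u$ arc-disjoint paths that end in $B$ and start in $u$ distinct segments. The whole of $Z_k$ has one. Indeed, $u$ other segments can each send one unit of flow to $Z_k$, spread over $m_0$ arc-disjoint paths, and we can apply integrality of flows. Let $B_k$ be the shortest final subpath of $Z_k$ with a feeding system. Choose such a system with the fewest arcs, and let $T_k$ be the set of indices of its starting segments. Its paths meet no segment with index outside $T_k$, since otherwise one of them could start later.

Let $B_k^-$ be $B_k$ without its first vertex. By Menger's theorem, there are fewer than $u$ \emph{exceptional} segments and a set $Y_k$ of fewer than $u$ arcs such that every path from a non-exceptional segment to $B_k^-$ uses $Y_k$. The first vertex of $B_k$ has a unique entering or a unique leaving arc, and we add this arc to $Y_k$.

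Select $r$ indices such that any two distinct selected indices $j,k$ satisfy $j\notin T_k$, $j+1\notin T_k$ and $j\notin\{k+1,\dots,k+ru\}$. Each $k$ excludes at most $2u+ru$ indices, and $m_0\ge r(2(2u+ru)+1)$, so this is possible by Tur\'an's theorem. From now on, the \emph{receivers} and \emph{sources} are the $B_k$ and $s_k$ with $k$ selected. Let $Y$ be the union of the selected sets $Y_k$, so that $|Y|\le ru$.

\smallskip
\emph{Step 2: linking the sources to a receiver.} We claim that for every receiver $B_k$ there are $r$ arc-disjoint paths to $B_k$, one from each source, that avoid the other receivers.

For each selected $i$, the \emph{stretch} $Z_{i+1},\dots,Z_{i+ru}$ contains no selected segment, and these stretches are pairwise disjoint. Fix a segment $Z_{i'}$ of the stretch that is not exceptional for any selected index. Choose a uniformly random path of the feeding system of $B_k$ among those whose starting segment $Z_a$ satisfies $a\notin\{k,k+1\}$. There are at least $u-2$ choices, and neither $a$ nor $a-1$ is selected.

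We define a random walk from $s_i$ to $B_k$. Follow the cycle into $Z_{i'}$. If $i'\neq a-1$, continue along a uniformly random member of a family of $m_0-ru$ arc-disjoint paths from $Z_{i'}$ to $Z_{a-1}$ that avoid $Y$; by the choice of $Y$, these paths avoid all receivers. Then follow the cycle to the start of the chosen feeding path, and follow that path until it meets $B_k$. The walk avoids the other receivers.

Summing over the $r$ sources, the expected load of any arc is at most
\[
1+\frac{r}{m_0-ru}+\frac{2r}{u-2}+\frac{r}{u-2}<1+\frac1r ,
\]
where the four terms correspond to the four parts of the walk. Scaling down gives a flow of value more than $r-1$ with unit capacities on the arcs and on the sources. Integrality proves the claim. We stop the $r$ paths at their first vertex in $B_k$. None of them enters a source, so by the degree condition they are vertex-disjoint outside $B_k$. Their last arcs are the \emph{input arcs} of $B_k$.

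\smallskip
\emph{Step 3: choosing the variables.} We work in the field $\bF((\tau))$ of Laurent series. Assign a character $\chi_k$ to each selected $k$, using each character $\Delta+1$ times. Let $V_0$ be the set of vertices that are neither sources nor in a receiver. Set $x_e=\tau a_e$ for each arc with head in $V_0$ and tail outside the receivers, with $a_e\in\bF$ chosen below. Set $x_e=\tau$ for the arcs of the receivers. The input arcs and the selected arcs $e_k$ get their values last. All other variables are zero.

A vector $f$ belongs to $\ker A_\chi(x)$ if and only if
\begin{equation}\label{eq:kernel}
f(v)=\sum_{v'v\text{ arc of }R}\chi(\gamma(v'v))\,x_{v'v}\,f(v')
\end{equation}
for every vertex $v$. The equations for $v\in V_0$ involve only $V_0$ and the sources, and their matrix on $V_0$ is the identity modulo $\tau$. So they determine $f$ on $V_0$ from its $r$ values at the sources. The equations along the receivers then determine the rest of $f$. Only the $r$ equations at the sources remain to be satisfied.

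Fix a selected $k$, take $\chi=\chi_k$, and let $v_1,\dots,v_r$ be the tails of the input arcs of $B_k$. Consider the linear map from the source values to $(f(v_1),\dots,f(v_r))$. It is invertible if the following square submatrix of $A_\chi(x)$ is: the rows are $V_0$, and the columns are $V_0$ and the sources, with $v_1,\dots,v_r$ removed. The paths of Step~2 give a nonzero term of its determinant, by matching each row on a path to its predecessor and every other row to itself. Different terms give different monomials in the $a_e$, so the determinant is a nonzero polynomial. As $\bF$ is infinite, we can fix the $a_e$ so that the map is invertible for every selected $k$.

Let $t_k$ be the tail of $e_k$, and let $y_1,\dots,y_r$ be the variables of the input arcs of $B_k$. Then $f(t_k)=\sum_i c_iy_if(v_i)$ for some nonzero constants $c_i$. By invertibility, we can choose the $y_i$ so that $f(t_k)=\tau^Nf(s_k)$ for all source values. For $N$ large, every $y_i$ lies in $\tau\bF[[\tau]]$. Set $x_{e_k}=\tau^{-N}/\chi_k(\gamma(e_k))$. Now equation~\eqref{eq:kernel} at $s_k$ holds identically for $\chi=\chi_k$. The choices for different receivers do not interact, since $f$ on $V_0$ depends on none of them.

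For each character, $\Delta+1$ of the $r$ remaining equations hold identically, so $\dim\ker A_\chi(x)>\Delta$. By Lemma~\ref{lem:vanish}, $P(x)=0$. On the other hand, the variables $x_{e_k}$ do not occur in $P$, and all other values lie in $\tau\bF[[\tau]]$. Hence $P(x)\equiv1\pmod\tau$, a contradiction.
\end{proof}

\paragraph{From weights to essential arcs.}
A solution inside the union of $L$ and a hub must use almost all of $L$, although no particular arc need be essential. We therefore pass to a subgraph in which many arcs are essential and the connectivity survives.

\begin{proof}[Proof of Lemma~\ref{lem:nohub}]
Let $\delta=1/(8m_0^3)$ and $t=\kappa(m_0+1)^2$. Let $m$ be a multiple of $m_0$ with $\delta m>7t+10$, let $\beta=1/(12m^3(t+1))$, and let $M$ be sufficiently large in terms of these constants. Suppose that there is an $(m,M)$-hub, with blocks $A_1,\dots,A_m$ in their order along the lane. Fix $m$ arc-disjoint \emph{hub paths} for each ordered pair of blocks. We may assume that $H$ is their union. There are fewer than $m^3$ hub paths, and each arc lies on at most $m^2$ of them. Let $\omega=w(H)$. Since $L$ is the lightest solution,
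\begin{equation}\label{eq:almost}
w(L\setminus L')\le\omega\quad\text{for every solution } L'\subseteq L\cup H .
\end{equation}
Call an interval \emph{thin} if its weight exceeds $\omega$ and at most $\delta m^3$ hub paths contain one of its internal vertices.

\smallskip
\emph{Case 1: every block contains a thin interval.} Choose one in each block $A_i$ with $i$ divisible by $m/m_0$. Let $G$ be the union of $L$ and of the hub paths that avoid the internal vertices of these $m_0$ intervals. A packing of $G$ contains all arcs of a chosen interval or none, so these arcs are essential by~\eqref{eq:almost}.

Delete one arc of each chosen interval from the cycle containing it. Each of the $m_0$ resulting paths contains at least $m/(2m_0)$ whole blocks. So $G$ contains at least $m^3/(4m_0^2)-m_0\delta m^3=m^3/(8m_0^2)$ hub paths from any one of them to any other. At least $m/(8m_0^2)\ge m_0$ arcs are needed to meet all these hub paths. By Menger's theorem, this contradicts Lemma~\ref{lem:essential}.

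\smallskip
\emph{Case 2: some block contains no thin interval.} Every arc of this block has weight at most $\omega$. Divide the block into consecutive arc-disjoint subpaths of weight in $(\omega,2\omega]$, called \emph{tiles}, and a remainder of weight at most $\omega$. Let $W$ be the union of the tiles, so that $w(W)\ge(M-1)\omega$.

A \emph{piece} is a nontrivial subpath of $W$, other than an arc of $H$, that has both ends and no internal vertex in $V(H)$. No interval of $W$ is thin, so each piece has weight at most $\omega$, and the pieces have total weight at least $w(W)-3\omega$. Let $\nu(v)$ be the total weight of the pieces having $v$ as an end. Then $\nu$ has total mass at most $2w(W)$, each vertex has mass at most $2\omega$, and each tile has mass at most $8\omega$.

Split the vertex sequence of each hub path into consecutive \emph{runs}, each of mass at most $2\beta w(W)$, so that every run except the last has mass at least $\beta w(W)$. Call the runs other than the last one \emph{full}. A hub path has at most $2/\beta$ full runs. As $M$ is large, each full run meets at least $3t+3$ tiles. For each full run, choose $3t+1$ of these, other than the first and last tile of $W$, and \emph{protect} each chosen tile and its two neighbors. The number of protected tiles is bounded independently of $M$.

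Let $G_0$ consist of $H$, the protected tiles, and the arcs of $L$ outside $W$. Choose a solution $L'\subseteq L\cup H$ such that $L'\setminus G_0$ is inclusion-wise minimal. By Observation~\ref{obs:basic}(c), we may assume that $L'$ has at most $\kappa$ cycles. Let $G=G_0\cup L'$. Every arc of $L'\setminus G_0$ is essential in $G$.

Let $Y$ be a set of at most $t$ arcs. Call $A_i$ \emph{intact} if $1<i<m$ and the interval from the start of $A_{i-1}$ to the end of $A_{i+1}$ has no arc in $Y$ or $W$. All but at most $3t+5$ blocks are intact. If $A_i$ and $A_j$ are intact, then every vertex of $A_i$ reaches every vertex of $A_j$ in $G-Y$. Indeed, we can follow the lane into $A_{i+1}$, take a hub path to $A_{j-1}$ avoiding $Y$ if $i+1\neq j-1$, and follow the lane again. Let $K(Y)$ be the strong component of $G-Y$ containing the intact blocks. Note that $K(Y)\subseteq K(Y')$ whenever $Y'\subseteq Y$.

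\smallskip
\emph{Claim: $K(Y)$ contains an essential arc.} At most $tm^2+2(3t+5)m^2<\delta m^3$ hub paths use $Y$ or have an end in a block that is not intact. All other hub paths lie in $K(Y)$. Since no tile is thin, every tile meets $K(Y)$. Hence a chosen tile lies entirely in $K(Y)$ if neither it nor its neighbors have an arc in $Y$. This fails for at most $3t$ chosen tiles, so every full run meets $K(Y)$.

It follows that a run lies entirely in $K(Y)$ if it is preceded and followed by full runs and the subpath formed by these three runs avoids $Y$. This fails for at most $3t+3$ runs of each hub path. So the vertices outside $K(Y)$ have total mass at most $m^3(3t+3)\cdot2\beta w(W)=w(W)/2$, and the pieces with both ends in $K(Y)$ have total weight at least $w(W)/2-3\omega$.

Among these pieces, discard those with an arc in $Y$ or in a protected tile, and those not contained in $L'$. The latter share no arc with $L'$, so they weigh at most $\omega$ in total by~\eqref{eq:almost}. The discarded weight is thus at most $\omega$ times a constant independent of $M$. Therefore some piece remains. It lies in $K(Y)$ and its arcs belong to $L'\setminus G_0$, which proves the claim.

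\smallskip
Call a subpath of $L'$ \emph{central} if it meets $K(Y)$ for every $Y$ with $|Y|<m_0$. By Menger's theorem, two disjoint central subpaths are joined in each direction by $m_0$ arc-disjoint paths of $G$. Take a cycle of $L'$, delete one arc, and scan the resulting path as follows. Take a shortest central initial subpath, extend it until the next arc is essential, delete that arc, and repeat on the rest. By Lemma~\ref{lem:essential}, fewer than $m_0$ rounds are completed.

A shortest central initial subpath is no longer central once its last vertex is removed. So all but at most $2m_0+1$ essential arcs of the cycle lie in at most $m_0$ subpaths that are not central. For each of these subpaths, choose a set $Y'$ of fewer than $m_0$ arcs such that $K(Y')$ avoids it. Let $Y$ be the union of these sets and of the remaining essential arcs, over all cycles of $L'$. Then $|Y|\le t$ and $K(Y)$ contains no essential arc, contradicting the claim.
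\end{proof}

\section{The dynamic program}\label{sec:dp}

Unlike the boxes of~\cite{LRS}, ours are not nested, since each has its own coordinates. The algorithm therefore stores actual paths and tests their disjointness directly. The boxes serve to keep the number of stored paths polynomial.

A \emph{state} consists of a box $X$ and a list of at most $p$ triples $(s_i,t_i,g_i)$ with $s_i,t_i\in X$ and $g_i\in\Gamma$. A \emph{realization} of the state is a list of vertex-disjoint paths in $D[X]$ in which the $i$-th path goes from $s_i$ to $t_i$ and has label $g_i$. The algorithm maintains a \emph{pool} of paths, which initially contains all one-vertex paths. A path is \emph{assembled} if it is obtained by joining at most $p$ paths of the pool by single arcs.
\begin{itemize}
\item The algorithm performs $n^2$ rounds. In each round, it finds for every state the lightest realization consisting of assembled paths, if there is one. At the end of the round, it adds the paths of these realizations to the pool.
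\item It then tries all families of at most $\kappa$ paths of the pool. It closes each path by the arc from its last vertex to its first, if this arc exists, and returns the lightest solution obtained in this way.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $n^{\cO(1)}$ states, and each round adds at most $p$ paths per state. Hence the pool always has size $n^{\cO(1)}$, and every step can be done by exhaustive search in polynomial time. Weights are only added, subtracted and compared.

\emph{Soundness.} The algorithm checks that its output is a solution.

\emph{Completeness.} It suffices to show that the lanes of $L$ end up in the pool. Let $\sigma_j=w(D)/(4C)^j$ for $j\ge0$. Every lane is $\sigma_0$-good, because a $\sigma_0$-spread set has at most $\kappa<C$ vertices. Call an interval \emph{missing} if it is $\sigma_j$-good for some $j$ and is not in the pool. There are at most $n^2$ intervals, so it is enough to show that each round adds a missing interval, if there is one.

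For large $j$, every $\sigma_j$-good interval is a single vertex. So we can choose a missing $\sigma_j$-good interval $I$ with $j$ maximum. Apply Lemma~\ref{lem:cut} to obtain a box $X$ and a partition of $X\cap V(L)$. By the choice of $j$, all parts are in the pool. Merge the parts contained in $I$ into the single path $I$. We obtain a list $\mathcal{I}$ of at most $p$ assembled paths, one of which is $I$. Consider the state given by $X$ and by the ends and labels of these paths.

Any realization of this state avoids the vertices of $L$ outside $X$. Substituting it for $\mathcal{I}$ in $L$ therefore gives a packing with the same number of cycles and the same label. As $L$ is the unique lightest solution, $\mathcal{I}$ is the unique lightest realization. Hence this round adds $I$ to the pool.
\end{proof}

\section{Two further problems}\label{sec:more}

\paragraph{Congruency-constrained circulations.}
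Here we are given a digraph with integer lower and upper bounds, arbitrary costs and labels $\gamma(e)\in\Gamma$ on its arcs. We seek a cheapest integer circulation $f$ with $\sum_e f(e)\gamma(e)=g$. This problem is a base case in the work of N\"agele, Santiago and Zenklusen~\cite{NSZ} on integer programs with bounded subdeterminants. They solve it by a randomized algorithm for costs encoded in unary. It includes finding a minimum-weight bipartite perfect matching whose number of red edges has a prescribed residue.

\begin{theorem}
For every fixed finite abelian group $\Gamma$, the congruency-constrained circulation problem can be solved in deterministic strongly polynomial time.
\end{theorem}

\begin{proof}
Ignore the labels, and compute a cheapest integer circulation $f_0$ and optimal potentials~\cite{Tar}. All residual arcs then have nonnegative reduced cost. Give backward residual arcs the negated label. For any feasible $f$, the difference $f-f_0$ is a sum of residual cycles within the residual capacities. Removing subfamilies of total label zero preserves feasibility and does not increase the cost. So some optimum uses fewer than $|\Gamma|$ residual cycles.

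Build a digraph with $|\Gamma|$ copies of each vertex. For each residual arc $uv$ of capacity $z$, add $\min(z,|\Gamma|)$ new vertices. Each of them receives an arc from every copy of $u$, carrying the reduced cost and the label of $uv$, and sends an arc of weight and label zero to every copy of $v$. Every packing projects to a residual circulation within the capacities, with the same cost and label. Conversely, every family of fewer than $|\Gamma|$ residual cycles within the capacities lifts to a packing. It remains to apply Theorem~\ref{thm:main} with target label $g-\sum_ef_0(e)\gamma(e)$, for both values of $b$.
\end{proof}

\paragraph{Min-sum cycle packing.}
Bentert et al.~\cite{BFG} showed that, for fixed $k$, one can find $k$ vertex-disjoint cycles of minimum total length in an undirected graph in polynomial time. We are not aware of such a result for digraphs. We use the theorem of Reed, Robertson, Seymour and Thomas~\cite{RRST}: for every $k$ there is an integer $h(k)$ such that every digraph has $k$ vertex-disjoint cycles or a set of at most $h(k)$ vertices meeting all cycles.

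\begin{theorem}
For every fixed $k$, one can find $k$ vertex-disjoint cycles of minimum total weight in a digraph with nonnegative arc weights in deterministic strongly polynomial time.
\end{theorem}

\begin{proof}
Let the solutions be the packings with exactly $k$ cycles, let $\Gamma$ be trivial, and let $\kappa=k$. Sections~\ref{sec:boxes} and~\ref{sec:dp} use only three facts about $L$: it has at most $\kappa$ cycles, substituting a realization preserves solutions, and there is no hub. The first two are clear. We show that there is no $(m,1)$-hub for $m=2h(2k+1)+2$.

Suppose that there is one, with blocks $A_1,\dots,A_m$ in order. Then $w(L\cup H)\le2w(L)$. So $L\cup H$ has no $2k+1$ disjoint cycles, as the $k$ lightest of them would be lighter than $L$. Hence at most $h(2k+1)$ vertices meet all its cycles. By the degree condition, so does a set $Y$ of at most $h(2k+1)$ arcs. For some $i$, the interval from the start of $A_{2i-1}$ to the end of $A_{2i}$ avoids $Y$. Some path of $H$ from $A_{2i}$ to $A_{2i-1}$ also avoids $Y$. Their union contains a cycle, a contradiction.
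\end{proof}

\end{document}
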